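\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pardeg}{\operatorname{par-deg}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphcor}[alphthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
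\numberwithin{equation}{section}

\title[Nonabelian Hodge theory on degenerating curves]{The Nonabelian Hodge Correspondence at the Boundary of the Moduli Space of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C07, 14H60, 14D06}
\keywords{Higgs bundle, harmonic metric, nodal curve, parabolic weights, semistable reduction}

\begin{document}

\begin{abstract}
We prove that the nonabelian Hodge correspondence is continuous in both directions when the curve acquires nodes, in every rank and jointly in the parabolic weights. We also prove that the harmonic bundles of a one-parameter family of polystable Higgs bundles have a limit on the nodal fibre whenever the characteristic polynomial stays bounded. The limit has rational weights and is found by maximizing a piecewise quadratic function.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

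A polystable Higgs bundle of degree zero on a compact Riemann surface carries a harmonic metric, and so determines a semisimple local system \cite{Hi87,Si88}. For zero Higgs field this is the Narasimhan--Seshadri theorem. Simpson extended the correspondence to parabolic Higgs bundles on punctured curves \cite{Si90}. The smooth locus of a nodal curve is a punctured curve, so there is a correspondence over each stratum of the Deligne--Mumford space \(\overline{\mathcal M}_{g,n}\). The problem is whether these correspondences fit together. When a curve degenerates, do the solutions of Hitchin's equation converge, and can the limit be read from the holomorphic data?

Degenerations of the algebraic moduli spaces were constructed by Gieseker \cite{Gi84} and by Balaji--Barik--Nagaraj \cite{BBN}. Degenerations of the moduli of unitary connections were studied by Daskalopoulos--Wentworth \cite{DW} and Biswas--Hurtubise \cite{BH}. For nonzero Higgs fields the closest analytic results are in low rank. Wolf studied harmonic maps from noded surfaces \cite{Wo}. Swoboda glued rank-two solutions on a noded surface, under nondegeneracy assumptions, to solutions on nearby smooth surfaces \cite{Sw}. Loftin extended the correspondence between cubic differentials and convex projective structures continuously over \(\overline{\mathcal M}_g\) \cite{Lo}; this concerns part of the Hitchin section in rank three. On a fixed punctured curve, continuity is known under restrictions on the weights, the residues or the stability; see \cite{Mo09,KW,DFY} and the survey \cite{Ba}. We know of no earlier answer for general Higgs bundles on degenerating curves.

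Our method comes from the work of Jiang and Li on parabolic Higgs sheaves over K\"ahler manifolds \cite{JL}. They keep a system of flags fixed and treat the weights as variables. To get estimates that survive when weights coalesce, they insert logarithmic factors along the flags of a comparison metric. A scalar barrier then controls the true solutions. We carry these devices over to the collars of a degenerating curve, and answer both questions in every rank.

\subsection{Difficulties}

The first difficulty is that the limit is usually not the restriction of the given bundle to the nodal curve. Suppose that two components meet in two nodes and a line bundle has degrees \(1\) and \(-1\) on them. The limit of its flat connections has holonomy \(-1\) around both nodes. Thus parabolic weights appear even if there were none at the start. In higher rank the lattices and the flags have to be found together with the weights.

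The second difficulty lies in the collars. Their lengths tend to infinity, possibly at different rates. The residue of the Higgs field may change its Jordan type in the limit, and its eigenvalues and the weights may collide. No single model solution covers all these cases.

The third difficulty is that the limit may be strictly semistable. Then the harmonic metrics need not converge, even after rescaling. Only the connections and Higgs fields converge, and only modulo gauge.

\subsection{Main results}

Let \(Y_i\) be punctured curves degenerating to a possibly disconnected punctured curve \(Y\), as in Setup~\ref{setup}. We say that parabolic Higgs bundles on \(Y_i\) \emph{converge holomorphically} if two conditions hold. They converge on compact subsets of \(Y\), and each collar has a holomorphic frame, with real weights, in which the Higgs field stays bounded and which converges at the ends. Definition~\ref{def:conv} makes this precise; it does not involve harmonic metrics. We write \(\gr E\) for the polystable bundle associated with a semistable \(E\), and \(\cH(E)\) for the harmonic bundle of a polystable \(E\).

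\begin{alphthm}\label{thm:A}
Let \((E_i,\theta_i)\) be polystable parabolic Higgs bundles of rank \(r\) and degree zero on \(Y_i\).
\begin{enumerate}
\item Suppose that they converge holomorphically to \((E,\theta)\), and that \((E,\theta)\) is semistable of degree zero on each component of \(Y\). Then \(\cH(E_i)\) converges to \(\cH(\gr E)\). On a component where \((E,\theta)\) is stable, the harmonic metrics themselves converge after constant rescaling.
\item Suppose that the characteristic polynomials of \(\theta_i\) are bounded on compact subsets of \(Y\). Then a subsequence converges holomorphically to a limit that is polystable of degree zero on each component.
\end{enumerate}
\end{alphthm}

Consequently \(\cH(E_i)\) converges to \(\cH\) if and only if every subsequence has a further subsequence converging holomorphically to a semistable \(E\) with \(\cH(\gr E)\simeq\cH\). In this sense Simpson's bijection is a homeomorphism over \(\overline{\mathcal M}_{g,n}\), for all weights at once, and the Hitchin map is proper.

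Along a one-parameter family no subsequence is needed. Let \(\cX\to\Delta\) be a projective family of connected curves over a disc with coordinate \(s\). Assume that \(\cX\) is smooth, that the fibres \(X_s\) are smooth for \(s\ne0\), and that \(X_0=\bigcup_v C_v\) is reduced with simple normal crossings. Every degeneration has such a model after base change. Let \(C_v^\circ\) be \(C_v\) with the nodes removed.

\begin{alphthm}\label{thm:B}
Let \(\cE\) be a vector bundle on \(\cX\), and let \(\theta\) be a meromorphic section of \(\End\cE\otimes\omega_{\cX/\Delta}\) with poles in \(X_0\) and holomorphic characteristic polynomial. Assume that \((\cE_s,\theta_s)\) is polystable of degree zero for \(s\ne0\).

Then \(\cE\) has a \(\theta\)-invariant parabolic structure along \(X_0\), with rational weights, whose graded bundle \(G_v\) on each \(C_v^\circ\) is semistable of degree zero. As \(s\to0\), the harmonic bundles \(\cH(\cE_s)\) converge on \(C_v^\circ\) to \(\cH(\gr G_v)\).
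\end{alphthm}

Nothing is assumed about \(\cE|_{X_0}\). The hypothesis on the characteristic polynomial is necessary, since it follows from convergence of the Higgs fields. The parabolic structure is a maximizer of the function \eqref{eq:Xi}. For \(\theta=0\), the theorem shows that the Narasimhan--Seshadri representations converge on every component, and that the limiting holonomy around each vanishing cycle has finite order.

\begin{alphcor}\label{cor:C}
Let \(\cX\to\Delta\) be as above, but with fibres of any dimension. Let \(\cE\) be a vector bundle on \(\cX\). Let \(\theta\) be a meromorphic section of \(\End\cE\otimes\Omega^1_{\cX/\Delta}(\log X_0)\) with poles in \(X_0\) and holomorphic characteristic polynomial. Assume that for \(s\ne0\) the pair \((\cE_s,\theta_s)\) is a polystable Higgs bundle with vanishing rational Chern classes. Then, for each component \(V\) of the smooth locus of \(X_0\), the characters of the associated local systems converge on \(\pi_1(V)\) as \(s\to0\).
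\end{alphcor}

The next statement extends the convergence part of Loftin's theorem to the whole Hitchin section \cite{Hi92} in every rank.

\begin{alphcor}\label{cor:D}
Let smooth curves \(X_i\) converge in \(\overline{\mathcal M}_g\) to a stable curve. Let \(q_{j,i}\in H^0(X_i,K_{X_i}^j)\), \(2\le j\le r\), converge on its smooth locus to \(q_j\). Then, on the fundamental group of each component of that locus, the Hitchin representations of \((q_{j,i})_j\) converge up to conjugation in \(\mathrm{PGL}_r(\CC)\). The limit is the monodromy of the tame harmonic bundle of \((q_j)_j\).
\end{alphcor}

We do not obtain rates of convergence, and Theorem~\ref{thm:B} is proved only for families without marked points.

\subsection{Outline of the proof}

\noindent\textit{The parabolic model.}
We consider all invariant parabolic structures along \(X_0\), and a function on them modelled on the second parabolic Chern character. Raising the weight of a graded subbundle changes this function, to first order, by the parabolic degree of the subbundle. So a maximizer has semistable graded bundles. Semistability of the generic fibre bounds the function above, and a bound on denominators shows that the supremum is attained. This is a parabolic form of Langton's method \cite{La}. For bundles on Mumford curves compare Faltings \cite{Fa}. The expectation that such limits are governed by non-archimedean harmonic norms is due to Haiden, Katzarkov, Kontsevich and Pandit; see \cite{BB} for quivers.

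\medskip\noindent\textit{Comparison metrics.}
At each end of a collar we triangularize the constant term of the Higgs field and insert logarithmic factors as in \cite[\S7.1]{JL}. The error in Hitchin's equation is then \(O(x^{-2})\) at depth \(x\), uniformly. A scalar barrier, as in \cite[\S7.3]{JL}, gives Theorem~\ref{thm:A}(2).

\medskip\noindent\textit{The limit.}
Approximate solutions with small \(L^1\) error are used in \cite{MS} to study large Higgs fields on a fixed curve. Here we do not glue the comparison metrics. We glue the scalar functions that compare them with the harmonic metric, one for each exterior power. These functions become constant on each component. The limits of all exterior powers of the identity map are therefore parallel, and this identifies the limit.

\subsection{Organization of the paper}

Section~\ref{sec:def} contains the definitions and the results we quote. Section~\ref{sec:model} constructs the parabolic model. Section~\ref{sec:barrier} builds the comparison metrics and the barrier, and Section~\ref{sec:limit} proves Theorem~\ref{thm:A}; these two sections do not use Section~\ref{sec:model}. Section~\ref{sec:arcs} proves the remaining statements.

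\section{Definitions and conventions}\label{sec:def}

\begin{setup}\label{setup}
Let \(\overline Y\) be a compact Riemann surface, possibly disconnected. Let \(P\subset\overline Y\) be finite, with disjoint coordinate discs \(|z_p|\le1\) about its points, and put \(Y=\overline Y\setminus P\). Take complex structures on \(\overline Y\) that converge smoothly to the given one and agree with it on the discs. Group some points of \(P\) into pairs \(\{p,p'\}\), and choose nonzero numbers \(s_i\to0\) for each pair. The curve \(Y_i\) is obtained from \(Y\), with the \(i\)-th complex structure, by joining the paired discs along \(z_pz_{p'}=s_i\). The unpaired points remain punctures.
\end{setup}

A convergent sequence in \(\overline{\mathcal M}_{g,n}\) has this form after we pass to a subsequence and remove the nodes and marked points of its terms. Each compact subset of \(Y\) embeds in \(Y_i\) for large \(i\).

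Write \(z=z_p=e^{-x+\sqrt{-1}\vartheta}\). A \emph{collar} of \(Y_i\) is a cylinder \(0\le x\le L\). Here \(L=-\log|s_i|\) for a pair and \(L=\infty\) for a puncture. Put \(d(x)=\min(x,L-x)\). On collars we use the metric \(dx^2+d\vartheta^2\) and write Higgs fields as \(\theta=f\,dz/z\). We put \(Y^T=Y\setminus\bigcup_p\{x>T\}\).

\begin{defn}[Parabolic Higgs bundles]
A parabolic structure at a puncture \(p\) is given by a holomorphic frame \(e_1,\dots,e_r\) on a punctured disc and real weights \(\alpha_a\). It consists of the meromorphic extension spanned by the frame and the function
\[
 \nu_p\Bigl(\sum g_ae_a\Bigr)=\min_a(\ord g_a+\alpha_a).
\]
The Higgs field must be meromorphic with \(\nu_p(fe)\ge\nu_p(e)\). At other points \(\nu_p\) is the order of vanishing. A subbundle with meromorphic basis \(u_1,\dots,u_m\) has degree
\[
 \pardeg=\sum_p\nu_p(u_1\wedge\dots\wedge u_m).
\]
Stability, semistability and polystability refer to \(\theta\)-invariant subbundles and are tested on each component.
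\end{defn}

A Hermitian metric is \emph{flat} if its Chern connection is flat. By diagonalizing the holonomy, a flat metric \(k\) on a collar has an orthogonal holomorphic frame with
\begin{equation}\label{eq:flat}
 |e_a|_k=|z|^{\alpha_a}.
\end{equation}
At a puncture, \(k\) therefore \emph{defines} a parabolic structure. The condition on \(\theta\) says that \(|f|_k\) is bounded.

\begin{defn}[Convergence]\label{def:conv}
Parabolic Higgs bundles \((E_i,\theta_i)\) on \(Y_i\) \emph{converge holomorphically} to \((E,\theta)\) on \(Y\) if there are smooth identifications \(E_i\simeq E\) over compact sets exhausting \(Y\), and flat metrics \(k_i\) on the collars, with the following properties.
\begin{enumerate}
\item The operators \(\bar\partial_{E_i}\) and the fields \(\theta_i\) converge in \(C^\infty_{\rm loc}\) to \(\bar\partial_E\) and \(\theta\).
\item We have \(|f_i|_{k_i}\le C\), and \(k_i\) defines the parabolic structure of \(E_i\) at each puncture.
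\item On each disc \(0<|z_p|<1\), the \(k_i\) converge in \(C^\infty_{\rm loc}\) to a flat metric \(k\) that defines the parabolic structure of \(E\).
\end{enumerate}
Harmonic bundles \emph{converge} if (1) holds for some identifications that are isometries.
\end{defn}

Convergence of harmonic bundles implies convergence of the monodromy on each component, up to conjugation.

For metrics \(K,h\) put \(\Psi(K)=F_K+[\theta,\theta^{\dagger K}]\), and
\[
 \dist(K,h)=\|\log K^{-1}h\|_{\rm op},\qquad
 u_m(K,h)=\log\Tr\textstyle\bigwedge^m(K^{-1}h).
\]
Thus \(h\) is harmonic if \(\Psi(h)=0\). Replacing \(K\) by \(K'\) changes \(u_m(K,h)\) and \(u_m(h,K)\) by at most \(m\dist(K,K')\). We regard \(\Delta u=(u_{xx}+u_{\vartheta\vartheta})\,dx\,d\vartheta\) and \(|\Psi(K)|\) as measures, so both are conformally invariant. Constants \(C,c>0\) do not depend on \(i\) unless indicated.

We use the following known results.

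\begin{thm}\label{thm:known}\leavevmode
\begin{enumerate}
\item \textup{(\cite{Si90}.)} A polystable parabolic Higgs bundle of degree zero has a harmonic metric \(h\), unique up to automorphism, with \(\dist(k,h)=O(\log(2+x))\) for each flat \(k\) defining the parabolic structure. Every harmonic bundle for which the eigenvalues of \(f\) are bounded at the punctures arises in this way.
\item \textup{(\cite[Lemma~3.1]{Si88}, applied to \(\bigwedge^mE\).)} For any two metrics,
\[
 \Delta u_m(K,h)\ge-C\bigl(|\Psi(K)|_K+|\Psi(h)|_h\bigr).
\]
\item \textup{(\cite[Lemmas~2.7 and~2.8]{Si92}, whose proofs are local.)} A sequence of harmonic bundles with locally bounded characteristic polynomials has locally bounded Higgs fields and a convergent subsequence.
\item \textup{(\cite{Do}; \cite[\S2.3]{MS} for punctures.)} A holomorphic bundle on a collar has a flat metric with prescribed boundary values. At a puncture, this metric can be required to define a given parabolic structure.
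\end{enumerate}
\end{thm}

\section{The parabolic model of a one-parameter family}\label{sec:model}

We work in the setting of Theorem~\ref{thm:B}. By relative GAGA we regard \(\cX\) as a projective scheme over \(\CC\{s\}\). Its geometric generic fibre carries a semistable Higgs bundle, since a destabilizing subbundle would spread to nearby fibres. Put \(\omega=\omega_{\cX/\Delta}\). Let \(I\) index the components, and let \(C_v\) have genus \(g_v\) and \(n_v\) nodes. Then
\[
 C_v^2=-n_v,\qquad C_v\cdot\omega=2g_v-2+n_v.
\]

\subsection{Lattices and weights}

A \emph{lattice} is a locally free subsheaf \(\cF\subset\cE(*X_0)\) of finite rank that equals \(\cE\) off \(X_0\). Reflexive sheaves on \(\cX\) are locally free. Hence a lattice amounts to an arbitrary choice of stalks at the generic points of the \(C_v\). It is \emph{invariant} if \(\theta\cF\subset\cF\otimes\omega\). Invariant stalks exist: by Cayley--Hamilton, \(\sum_{j<r}\theta^j\cE\) is one, after trivializing \(\omega\).

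\begin{defn}
A \emph{model} consists, for each \(v\), of a chain of invariant stalks and weights
\[
 F_{v,0}\supsetneq F_{v,1}\supsetneq\dots\supsetneq F_{v,l}=sF_{v,0},
 \qquad 0\le c_{v,1}\le\dots\le c_{v,l}\le1 .
\]
It defines a function \(N_v\) on nonzero rational sections, with \(N_v=c_{v,j}\) on \(F_{v,j-1}\setminus F_{v,j}\) and \(N_v(se)=N_v(e)+1\). For \(t\in[0,1]^I\), let \(\cE^t\) be the invariant lattice with stalks \(\{N_v\ge t_v\}\).
\end{defn}

We identify models with the same functions \(N_v\). Each model then has a representative whose weights are distinct and less than one.

Near a node of \(C_v\) and \(C_u\), choose coordinates with \(zw=s\) and \(C_v=\{w=0\}\). There are a local frame \(e_a\) of \(\cE^0\) and numbers \(c_a,b_a\in[0,1)\) such that
\begin{equation}\label{eq:split}
 \cE^t=\bigoplus_a\mathcal O\,w^{\lceil t_v-c_a\rceil}z^{\lceil t_u-b_a\rceil}e_a .
\end{equation}
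This is the usual local splitting of a parabolic bundle on a surface. To see it, give the two chains distinct rational weights and extract roots of \(z\) and \(w\). The chains define an equivariant reflexive module on the cover. That module is free and has a basis of eigenvectors.

For \(c\in[0,1)\), let \(G_v^c\) be the Higgs bundle on \(C_v^\circ\) with generic fibre \(\{N_v\ge c\}/\{N_v>c\}\), obtained by reducing the lattices \(\cE^t\). At a node it has the frame \(\{e_a:c_a=c\}\), and we give \(e_a\) the weight \(b_a-c_a\). Put \(G_v=\bigoplus_cG_v^c\). The determinant of \(G_v\), extended by these frames, is \(\det\cE^0|_{C_v}\). The weights on the two sides of a node are opposite. Therefore
\begin{equation}\label{eq:total}
 \sum_v\pardeg G_v=\deg\cE_s=0 .
\end{equation}

For two lattices put \(\chi(\cF,\cF')=\chi(\cF/\cF'')-\chi(\cF'/\cF'')\), where \(\cF''\) is any lattice contained in both. Define the divisor \(Z(\cF)\), supported in \(X_0\), by \(\det\cF=(\det\cE)(Z(\cF))\). Set
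\begin{equation}\label{eq:Xi}
 \begin{aligned}
 Q(\cF,t)&=\chi(\cF,\cE)+Z(\cF)\cdot\Bigl(\sum_vt_vC_v+\tfrac12\omega\Bigr),\\
 \Xi(N)&=\int_{[0,1]^I}Q(\cE^t,t)\,dt .
 \end{aligned}
\end{equation}
This imitates the Iyer--Simpson formula for the parabolic Chern character \cite{IS}; see also \cite[\S2]{JL}.

\begin{lem}\label{lem:var}
Let \(G'\subset G_v^c\) be an invariant subbundle of rank \(r'\). For small \(\epsilon>0\), let \(N^\epsilon\) be the model obtained by inserting \(G'\) in the chain with weight \(c+\epsilon\). Then
\[
 \Xi(N^\epsilon)-\Xi(N)=\epsilon\pardeg G'-\tfrac12n_vr'\epsilon^2 .
\]
\end{lem}

\begin{proof}
The lattice \(\cE^t\) changes only for \(c<t_v\le c+\epsilon\). There it grows, and the quotient is a bundle \(G'_t\) on \(C_v\) extending \(G'\). So \(Q\) increases by
\[
 \deg G'_t+r'(1-g_v)+r'\Bigl(-n_vt_v+\sum_{\rm nodes}t_u+g_v-1+\frac{n_v}2\Bigr).
\]
At a node, choose a frame of \(G'\) splitting its parabolic structure, with weights \(b'_a-c\). By \eqref{eq:split}, \(G'_t\) is spanned there by the frame vectors multiplied by \(z^{\lceil t_u-b'_a\rceil}\). The average of \(-\lceil t_u-b'_a\rceil\) over \(t_u\in[0,1]\) is \(b'_a-1\). Hence the average of \(\deg G'_t\) over the variables \(t_u\), \(u\neq v\), is \(\pardeg G'+n_vr'(c-1)\). The average increase of \(Q\) is then \(\pardeg G'-n_vr'(t_v-c)\). Integrating over \(t_v\) gives the formula.
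\end{proof}

\subsection{An upper bound}

\begin{lem}\label{lem:bound}
The function \(Q(\cF,t)\) is bounded above as \(\cF\) ranges over invariant lattices and \(t\) over \([0,1]^I\).
\end{lem}

\begin{proof}
We use a variant of Gieseker's determinant tensor \cite{Gi77}. Let \(\cL\) be a sufficiently ample line bundle on \(\cX\), of degree \(\ell\) on the fibres. Let \(H\) be the space of sections of \(\cE\otimes\cL\) on the generic fibre, which has genus \(g\). Then \(n=\dim H=r(\ell+1-g)\).

\smallskip\noindent\textbf{Step 1. Sections of invariant subbundles.}
We claim that every invariant subbundle \(U\) of rank \(\rho\) on the geometric generic fibre satisfies
\begin{equation}\label{eq:h0}
 h^0(U\otimes\cL)\le\rho n/r .
\end{equation}
Let \(\mu\ge0\) be the maximal slope of a subbundle of \(\cE\) on that fibre. Put \(B=r(\mu+g)\) and take \(\ell>B+2g\). If all Harder--Narasimhan slopes of \(U\) are at least \(-B\), then \(H^1(U\otimes\cL)=0\), and \eqref{eq:h0} follows from \(\deg U\le0\). Otherwise use that a semistable bundle of slope \(\sigma\) has at most \(\max(\sigma+1,0)\) sections per unit of rank. This gives
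\[
 h^0(U\otimes\cL)\le(\rho-1)(\mu+\ell+1)+\ell+1-B\le\rho(\ell+1-g).
\]

\smallskip\noindent\textbf{Step 2. A semistable tensor.}
Define \(T\in\Hom(H^{\otimes r},W)\) by
\[
 T(\xi_1,\dots,\xi_r)=\bigl(\theta^{j_1}\xi_1\wedge\dots\wedge\theta^{j_r}\xi_r\bigr)_{0\le j_1,\dots,j_r<r}.
\]
Here \(W\) is the sum of the spaces of sections of \(\det\cE\otimes\cL^r\otimes\omega^{j_1+\dots+j_r}\) on the generic fibre.

Over the algebraic closure, take a basis \(\xi_1,\dots,\xi_n\) of \(H\) with weights \(\gamma_1\le\dots\le\gamma_n\) of sum zero. Let \(r_j\) be the rank of the invariant subbundle generated by \(\xi_1,\dots,\xi_j\). Then \(r_n=r\), and \(r_j\ge rj/n\) by \eqref{eq:h0}. Some nonzero component of \(T\) uses \(\xi_j\) exactly \(r_j-r_{j-1}\) times for each \(j\). Its weight is
\[
 r\gamma_n-\sum_{j<n}r_j(\gamma_{j+1}-\gamma_j)\le\frac rn\sum_j\gamma_j=0 .
\]
By the Hilbert--Mumford criterion, \(T\) is semistable for \(\mathrm{SL}(H)\). So there is a homogeneous invariant polynomial \(\Phi\), with rational coefficients and positive degree, such that \(\Phi(T)\ne0\). It satisfies \(\Phi(T\circ A)=(\det A)^e\Phi(T)\) for some \(e>0\).

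\smallskip\noindent\textbf{Step 3. Lattices with bounded determinant.}
Suppose that the coefficients of \(Z(\cF)\) lie in \([0,r)\). Let \(A\in\mathrm{GL}(H)\) carry a basis of \(H^0(\cX,\cE\otimes\cL)\) to a basis of \(H^0(\cX,\cF\otimes\cL)\). Since \(\cF\) is invariant, the components of \(T\circ A\) are sections of
\[
 (\det\cE)(rX_0)\otimes\cL^r\otimes\omega^{j_1+\dots+j_r}
\]
on \(\cX\). These sections form a fixed \(\CC\{s\}\)-lattice in \(W\). Evaluating \(\Phi\) gives \(-\ord\det A\le C\). Since \(H^1(\cX,\cE\otimes\cL)=0\),
\[
 \begin{aligned}
 \chi(\cF,\cE)+Z(\cF)\cdot\cL&=\chi(\cF\otimes\cL,\cE\otimes\cL)\\
 &=-\ord\det A-\operatorname{length}H^1(\cX,\cF\otimes\cL)\le C .
 \end{aligned}
\]
There are finitely many possible \(Z(\cF)\), so \(Q(\cF,t)\le C\).

\smallskip\noindent\textbf{Step 4. General lattices.}
Every invariant lattice has the form \(\cF(D)\), with \(\cF\) as in Step~3 and \(D\) supported in \(X_0\). Riemann--Roch gives
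\[
 Q(\cF(D),t)=Q(\cF,t)+\frac r2D^2+D\cdot\Bigl(\det\cF+r\sum_vt_vC_v\Bigr).
\]
The right side does not change when \(X_0\) is added to \(D\), because \(\deg\cE_s=0\). The intersection form is negative definite modulo \(X_0\), by Zariski's lemma. Hence the right side is bounded above.
\end{proof}

\subsection{Existence of the model}

\begin{prop}\label{prop:model}
The function \(\Xi\) attains its maximum at a model with rational weights. For every maximizer, each \(G_v\) is semistable of degree zero.
\end{prop}

\begin{proof}
Fix the chains. Then the weights range over a product of closed simplices, on which \(\Xi\) is a polynomial. In the interior, Lemma~\ref{lem:var} and \eqref{eq:split} give
\[
 \frac{\partial\Xi}{\partial c_{v,j}}=\pardeg G_v^{c_{v,j}}
 =d_{v,j}+\sum_{\rm nodes}\sum_{j'}m_{jj'}(c_{u,j'}-c_{v,j}).
\]
Here \(d_{v,j}\) is an integer. The number \(m_{jj'}\le r\) counts the vectors of the frame at the node that lie in step \(j\) for \(v\) and in step \(j'\) for \(u\). When all weights vanish, \(\Xi\in\frac12\ZZ\). Thus \(\Xi\) is the sum of a half-integer, an integral linear form, and a quadratic form from a finite list that does not depend on the chains.

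The maximum for these chains is attained in the relative interior of a face. The critical points of \(\Xi\) on the affine span of that face form a rational affine subspace, on which \(\Xi\) is constant. So the maximum is attained at a rational point. By Cramer's rule, the subspace also contains a point whose denominators divide an integer \(D_0\) depending only on the finite list. The maximum therefore lies in \((2D_0^2)^{-1}\ZZ\).

By Lemma~\ref{lem:bound}, these maxima are bounded above as the chains vary. Hence one of them is the largest.

At a maximizer, Lemma~\ref{lem:var} gives \(\pardeg G'\le0\) for every invariant \(G'\subset G_v^c\). This includes \(G'=G_v^c\), so \eqref{eq:total} forces every \(G_v^c\) to have degree zero. Thus each \(G_v^c\) is semistable of degree zero, and so is their sum.
\end{proof}

\section{Comparison metrics and scalar barriers}\label{sec:barrier}

We return to Setup~\ref{setup}. In this section \((E_i,\theta_i)\) is polystable of degree zero with harmonic metric \(h_i\). The \(k_i\) are flat metrics on the collars satisfying Definition~\ref{def:conv}(2). We pass to subsequences freely.

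\subsection{Logarithmic metrics at the ends}

\begin{lem}\label{lem:end}
There are numbers \(\beta_i\to0\) and, for each \(p\in P\), metrics \(K_{p,i}\) on the part \(0\le x\le2L/3\) of the collar at \(p\), such that
\[
 \dist(k_i,K_{p,i})\le\beta_ix+C\log(1+x),\qquad
 |\Psi(K_{p,i})|\le\frac C{(1+x)^2}.
\]
\end{lem}

\begin{proof}
Take a frame as in \eqref{eq:flat}. After shifting the weights by integers, we may assume that they converge: \(\alpha_a\to\bar\alpha_a\in[0,1)\). Put \(\beta_i=2\max|\alpha_a-\bar\alpha_a|\), with the maximum taken over all ends. Group the indices according to the value of \(\bar\alpha_a\).

Expand the entries of \(f_i\) in Laurent series. The term \(z^n\) in the entry \((a,b)\) has \(k_i\)-norm proportional to \(e^{-\mu x}\), where \(\mu=n+\alpha_a-\alpha_b\). By Cauchy's estimate this norm is at most \(C\) on the whole collar. Hence it is at most \(Ce^{-|\mu|d(x)}\). For large \(i\) we have \(|\mu|\ge c(1+|n|)\), unless \(n=0\) and \(a,b\) are in the same group. Therefore
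\begin{equation}\label{eq:M}
 |f_i-M_i|_{k_i}\le Ce^{-cd(x)},
\end{equation}
where \(M_i\) is a constant bounded matrix preserving the groups.

Make a constant unitary change of frame within each group so that \(M_i\) is upper triangular. Call the new frame \(e'_1,\dots,e'_r\). Let \(K_{p,i}\) make it orthogonal, with
\[
 |e'_a|=e^{-\bar\alpha_ax}(1+x)^{2a}.
\]
The bound on the distance is immediate. The curvature of this metric is \(O((1+x)^{-2})\), and so is the norm of the strictly upper triangular part of \(M_i\). Since \(d(x)\ge x/2\) on our region and \(\beta_i\to0\), \eqref{eq:M} shows that \(f_i-M_i\) decays exponentially for \(K_{p,i}\) as well. Thus, in a unitary frame, \(f_i\) is a bounded diagonal matrix plus \(O((1+x)^{-2})\). Hence \([f_i,f_i^\dagger]=O((1+x)^{-2})\).
\end{proof}

\subsection{Gluing scalar functions}

The next lemma is the familiar gluing of subharmonic functions by a maximum.

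\begin{lem}\label{lem:glue}
Let \(u\) be defined for \(x\le2T\) and \(u'\) for \(x\ge T\). Assume that both are Lipschitz, that \(\Delta u\ge-e\) and \(\Delta u'\ge-e'\) with \(e,e'\ge0\), and that \(|u-u'|<A\) on the overlap. Then there is a Lipschitz function \(v\), equal to \(u\) for \(x\le T\) and to \(u'\) for \(x\ge2T\), such that
\[
 \Delta v\ge-e-e'-\eta .
\]
Here \(\eta\ge0\) depends only on \(x\), is supported in \([T,2T]\), and satisfies \(\int\eta\le CA/T\).
\end{lem}

\begin{proof}
Let \(\rho(x)\) increase from \(0\) near \(T\) to \(1\) near \(2T\), with \(|\rho''|\le CT^{-2}\). On the overlap take
\[
 v=\max\bigl(u-2A\rho,\ u'-2A(1-\rho)\bigr),\qquad \eta=2A|\rho''|.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:collar}
Fix \(m\). On each collar there is a Lipschitz function \(v_i\) with
\[
 \Delta v_i\ge-C(1+d)^{-2}-\eta_i,\qquad \eta_i=\eta_i(x)\ge0,\qquad\int\eta_i\to0 .
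\]
At each end it equals \(u_m(K_{p,i},h_i)\) for \(x\le T_i\), where \(T_i\to\infty\). It vanishes near a puncture. The same holds with \(u_m(h_i,K_{p,i})\) in place of \(u_m(K_{p,i},h_i)\).
\end{lem}

\begin{proof}
By Theorem~\ref{thm:known}(2) and Lemma~\ref{lem:end}, the Laplacian of \(u_m(K_{p,i},h_i)\) is at least \(-C(1+x)^{-2}\).

On a finite collar, the functions from the two ends differ by at most \(C(\beta_iL+\log L)\) on \([L/3,2L/3]\). Apply Lemma~\ref{lem:glue} with \(T=L/3\). Then \(\int\eta_i\le C(\beta_i+L^{-1}\log L)\).

At a puncture, Theorem~\ref{thm:known}(1) gives
\[
 |u_m(K_{p,i},h_i)|\le C\beta_ix+C_i\log(2+x),
\]
where \(C_i\) may depend on \(i\). Apply Lemma~\ref{lem:glue} with \(u'=0\) and \(T\ge i\) so large that \(\int\eta_i\le C\beta_i+1/i\). The proof for the other order of the two metrics is the same.
\end{proof}

\begin{prop}\label{prop:barrier}
Assume also that \(k_i=h_i\) on the boundary of the collars. Then at each end
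\[
 \dist(k_i,h_i)\le C\log(2+x)+\epsilon_ix\qquad(0\le x\le T_i),
\]
where \(\epsilon_i\to0\).
\end{prop}

\begin{proof}
Take \(m=1\) in Lemma~\ref{lem:collar}. Since \(K_{p,i}=k_i\) at \(x=0\), we have \(v_i=\log r\) on the boundary. Let \(\mathcal G\) be the Dirichlet Green function of \(-d^2/dx^2\) on \([0,L]\), with \(\mathcal G(x,y)=\min(x,y)\) if \(L=\infty\). It satisfies \(0\le\mathcal G(x,y)\le\min(d(x),d(y))\). The barrier
\[
 b_i(x)=\int_0^L\mathcal G(x,y)\bigl(C(1+d(y))^{-2}+\eta_i(y)\bigr)dy
\]
therefore obeys \(0\le b_i\le C\log(2+d)+d\int\eta_i\).

The function \(v_i-b_i\) is subharmonic and bounded above. By the maximum principle, \(v_i\le\log r+b_i\). This bounds the logarithm of the largest eigenvalue of \(K_{p,i}^{-1}h_i\). The other order of the metrics bounds that of its inverse. Now use Lemma~\ref{lem:end}.
\end{proof}

\subsection{Metrics on the compact part}

Let \((E,\theta)\) be semistable of degree zero on \(Y\), and let \(k\) be a flat metric defining its parabolic structure. Let \(h\) be a harmonic metric on \(\gr E\).

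\begin{lem}\label{lem:thick}
There are smooth isomorphisms \(g_R:E\to\gr E\) with the following properties as \(R\to\infty\).
\begin{enumerate}
\item They carry \((\bar\partial_E,\theta)\) to pairs converging in \(C^\infty_{\rm loc}\) to those of \(\gr E\).
\item The metric \(K_R=g_R^*h\) satisfies \(\int_{Y^{2R}}|\Psi(K_R)|\le1/R\).
\item We have \(\dist(k,K_R)\le C\log R\) for \(R\le x\le2R\).
\end{enumerate}
\end{lem}

\begin{proof}
Take a Jordan--H\"older filtration \(E=E^0\supset E^1\supset\cdots\). Near each puncture choose a meromorphic frame splitting both this flag and the parabolic structure. Extend the resulting local splittings to a smooth splitting \(E\simeq\gr E\). Compose it with multiplication by \(R^{-Aj}\) on \(E^j/E^{j+1}\), where \(A\) is a large constant. This defines \(g_R\).

The off-diagonal terms of \(\bar\partial_E\) and \(\theta\) raise \(j\), so they acquire a factor at most \(R^{-A}\). This proves (1). The off-diagonal terms of \(\bar\partial_E\) have compact support. Before scaling, all terms of \(f\) are bounded for the flat metric of the chosen frame. By Theorem~\ref{thm:known}(1), their \(h\)-norms are \(O((1+x)^{C})\), with \(C\) independent of \(A\). Thus \(|\Psi(K_R)|=O(R^{2C-A})\) on \(Y^{2R}\), and (2) holds for large \(A\). Theorem~\ref{thm:known}(1) also gives (3).
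\end{proof}

\section{Compactness and identification of the limit}\label{sec:limit}

\subsection{The comparison functions become constant}

Assume the hypotheses of Theorem~\ref{thm:A}(1). Use the identifications \(E_i\simeq E\) to regard \(K_i=K_{R_i}\) as a metric on \(E_i\) over \(Y^{2R_i}\). We choose \(R_i\to\infty\) so slowly that the following hold.
\begin{itemize}
\item We have \(2R_i<T_i\), and \(\dist(k_i,k)\le1\) for \(R_i\le x\le2R_i\).
\item For the structure \((\bar\partial_{E_i},\theta_i)\) we have \(\int_{Y^{2R_i}}|\Psi(K_i)|\le2/R_i\).
\item The maps \(g_{R_i}\) carry \((\bar\partial_{E_i},\theta_i)\) to pairs converging to those of \(\gr E\).
\end{itemize}

\begin{prop}\label{prop:const}
For each \(m\) and each component \(Y'\) of \(Y\), there are constants \(a_{m,i}\) such that
\[
 u_m(K_i,h_i)-a_{m,i}\longrightarrow0\quad\text{in }L^1_{\rm loc}(Y').
\]
\end{prop}

\begin{proof}
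\noindent\textbf{Step 1. A function on the closed curve.}
On \(R_i\le x\le2R_i\), the function \(u_m(K_i,h_i)\) differs from the function \(v_i\) of Lemma~\ref{lem:collar} by at most \(C(\log R_i+\beta_iR_i)\). Glue them by Lemma~\ref{lem:glue}. We obtain a Lipschitz function \(w_i\) on the compactification of \(Y_i\). It equals \(u_m(K_i,h_i)\) on \(Y^{R_i}\), and the negative part of \(\Delta w_i\) has mass at most
\[
 C\Bigl(\frac{\log R_i}{R_i}+\beta_i+\int\eta_i\Bigr)\longrightarrow0 .
\]
The total mass of \(\Delta w_i\) is zero. Hence its total variation \(\epsilon_i\) tends to zero.

\smallskip\noindent\textbf{Step 2. Truncation.}
We argue as in \cite{BG}, which needs no uniform geometry on the collars. Let \(\Omega\subset Y'\) be a compact connected domain with smooth boundary. Let \(a\) be a median of \(w_i\) on \(\Omega\). For \(T>0\) put \(w_{i,T}=\max(-T,\min(w_i-a,T))\). Integration by parts on the closed curve gives
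\[
 \int|\nabla w_{i,T}|^2=-\int w_{i,T}\,\Delta w_i\le T\epsilon_i .
\]
The function \(w_{i,T}\) has median zero on \(\Omega\). The Sobolev--Poincar\'e inequality on \(\Omega\) therefore gives \(\|w_{i,T}\|^2_{L^4(\Omega)}\le CT\epsilon_i\). So the area of \(\Omega\cap\{|w_i-a|\ge T\}\) is at most \(C\min(1,\epsilon_i^2T^{-2})\). Integrating over \(T\), we get \(\|w_i-a\|_{L^1(\Omega)}\le C\epsilon_i\).

The constants for two nested domains differ by \(o(1)\). Hence one choice works on all of \(Y'\).
\end{proof}

\subsection{Limits of exterior powers}

The next lemma uses the classical description of a limit of isomorphisms as a complete collineation.

\begin{lem}\label{lem:coll}
Let \(V,V'\) be semisimple representations of dimension \(r\) of a group, and let \(\phi_i:V\to V'\) be linear isomorphisms. Suppose that, for each \(m\), suitable multiples of \(\bigwedge^m\phi_i\) converge to a nonzero equivariant map \(\gamma_m\). Then \(V\simeq V'\) as representations.
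\end{lem}

\begin{proof}
Choose Hermitian norms and take singular value decompositions, with singular values \(\sigma_1\ge\dots\ge\sigma_r\). After passing to a subsequence, the orthonormal bases converge to bases \(p_a\) of \(V\) and \(q_a\) of \(V'\), and the ratios \(\sigma_{a+1}/\sigma_a\) converge. Let \(0=m_0<m_1<\dots<m_l=r\), where the intermediate terms are the indices \(a\) at which the ratio tends to zero. Put
\[
 V^j=\langle p_a:a>m_j\rangle,\qquad V'_j=\langle q_a:a\le m_j\rangle .
\]

The map \(\gamma_{m_j}\) has rank one. It factors through an isomorphism \(\det(V/V^j)\to\det V'_j\). Equivariance shows that \(V^j\) and \(V'_j\) are invariant, and that these two characters agree.

The map \(\gamma_{m_j+1}\) is nonzero on a basis vector only if that vector is \(p_1\wedge\dots\wedge p_{m_j}\wedge p_a\) with \(m_j<a\le m_{j+1}\). It is nonzero on all of these. So it induces an equivariant isomorphism
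\[
 \det(V/V^j)\otimes V^j/V^{j+1}\longrightarrow\det V'_j\otimes V'_{j+1}/V'_j .
\]
Thus the two filtrations have isomorphic quotients. Semisimplicity completes the proof.
\end{proof}

\subsection{Continuity of the correspondence}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
\noindent\textbf{Part (1).}
By Theorem~\ref{thm:known}(3), every subsequence of \(\cH(E_i)\) has a further subsequence converging to a harmonic bundle \(\cH\). It suffices to show that \(\cH\simeq\cH(\gr E)\) on each component \(Y'\).

Identify \((E_i,K_i)\) isometrically with \((\gr E,h)\) by \(g_{R_i}\). Identify \((E_i,h_i)\) isometrically with \(\cH\), as in Definition~\ref{def:conv}. The identity of \(E_i\) becomes a map \(\phi_i:\gr E\to\cH\). It intertwines two convergent sequences of holomorphic structures and Higgs fields. Put
\[
 \gamma_{m,i}=e^{-a_{m,i}/2}\textstyle\bigwedge^m\phi_i,
 \qquad\text{so that}\qquad
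 \log|\gamma_{m,i}|^2=u_m(K_i,h_i)-a_{m,i}.
\]
This function tends to zero in \(L^1_{\rm loc}\) by Proposition~\ref{prop:const}. Its Laplacian is locally bounded below by Theorem~\ref{thm:known}(2). The mean value inequality then bounds \(|\gamma_{m,i}|\) on compact sets.

By elliptic regularity, a subsequence converges smoothly to a morphism of Higgs bundles \(\gamma_m:\bigwedge^m\gr E\to\bigwedge^m\cH\) with \(|\gamma_m|=1\). Both bundles are harmonic, so the Bochner formula reads
\[
 0=\Delta|\gamma_m|^2=c\bigl(|\partial\gamma_m|^2+|[\theta^\dagger,\gamma_m]|^2\bigr).
\]
Thus \(\gamma_m\) is parallel for the Chern connections, and it intertwines \(\theta^\dagger\) as well as \(\theta\).

Fix \(y\in Y'\). On the fibre at \(y\) of a harmonic bundle, consider the Chern holonomies along loops. Consider also the operators \(\exp\theta(\xi)\) and \(\exp\theta^\dagger(\bar\xi)\), for all tangent vectors \(\xi\), transported to \(y\) along all paths. The free group on these labels acts on the fibres of both \(\gr E\) and \(\cH\). The actions are closed under adjoints, so they are semisimple, and each \(\gamma_m(y)\) is equivariant. By Lemma~\ref{lem:coll} the two fibres are isomorphic representations. Polar decomposition makes the isomorphism unitary. Parallel transport extends it to an isomorphism of harmonic bundles.

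If \(E\) is stable on \(Y'\), then \(K_i=h\) there. The endomorphism \(\gamma_1^\dagger\gamma_1\) is parallel and commutes with \(\theta\), so it is scalar. Since \(|\gamma_1|=1\), we get \(re^{-a_{1,i}}h_i\to h\) smoothly on compact sets.

\smallskip\noindent\textbf{Part (2).}
By Theorem~\ref{thm:known}(3), we may assume that \(\cH(E_i)\) converges to a harmonic bundle \((E,\theta,h)\) on \(Y\). By Theorem~\ref{thm:known}(4), there are flat metrics \(k_i\) on the collars that equal \(h_i\) on the boundary and define the parabolic structures at the punctures. The function \(|f_i|^2_{k_i}\) is subharmonic and is bounded near a puncture. Its boundary values are bounded independently of \(i\). So \(|f_i|_{k_i}\le C\), and Proposition~\ref{prop:barrier} applies.

It follows that the frames \eqref{eq:flat} and their inverses are locally bounded for \(h_i\), once they are normalized at the end in question and their weights are chosen bounded. They are holomorphic, so a subsequence converges smoothly. Hence \(k_i\) converges to a flat metric \(k\) with
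\[
 |f|_k\le C,\qquad\dist(k,h)\le C\log(2+x).
\]
By Theorem~\ref{thm:known}(1), \(h\) is the harmonic metric of a polystable parabolic Higgs bundle of degree zero. The second inequality shows that \(k\) defines the same parabolic structure. All conditions of Definition~\ref{def:conv} now hold.
\end{proof}

\section{Limits in families}\label{sec:arcs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take the model of Proposition~\ref{prop:model}, with rational weights. The coordinates \(zw=s\) at the nodes, and a smooth trivialization of the family away from them, put any sequence \(X_{s_i}\) with \(s_i\to0\) in the form of Setup~\ref{setup}. Here \(Y=\coprod_vC_v^\circ\). By Theorem~\ref{thm:A}(1), it suffices to show that \((\cE_s,\theta_s)\) converges holomorphically to \(\coprod_vG_v\).

Cover \(C_v^\circ\) by frames \(e_a\) of \(\cE^0\) adapted to the chain at \(v\), with \(c_a=N_v(e_a)\in[0,1)\). On \(X_s\) use the holomorphic frames \(|s|^{-c_a}e_a\). An entry \(A_{ab}\) of a transition matrix, or of \(\theta\), is replaced by \(|s|^{c_a-c_b}A_{ab}\). We have \(\ord_sA_{ab}\ge c_b-c_a\), and the inequality is strict when \(c_a\ne c_b\). So these entries tend to zero when \(c_a\neq c_b\). The other entries converge to those of \(G_v\). A partition of unity now gives Definition~\ref{def:conv}(1).

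On the collar at a node, take the frame \eqref{eq:split}. Make it orthogonal, with
\[
 |e_a|_{k_s}=|z|^{b_a}|w|^{c_a}=|s|^{c_a}|z|^{b_a-c_a}=|s|^{b_a}|w|^{c_a-b_a}.
\]
This metric is flat. Invariance of the lattices \(\cE^t\) says that \(f_{ab}\) vanishes to order at least \(c_b-c_a\) in \(w\) and at least \(b_b-b_a\) in \(z\). Hence \(|f|_{k_s}\le C\). In the rescaled frames at the two ends, the norms are \(|z|^{b_a-c_a}\) and \(|w|^{c_a-b_a}\). These define the parabolic structures of \(G_v\) and \(G_u\), as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Embed \(\cX\) in \(\mathbb P^M\times\Delta\) and cut it by general hyperplanes down to a family of curves. After shrinking \(\Delta\), this family has a smooth total space and a reduced normal crossing central fibre. The restriction of a harmonic bundle to a curve is harmonic, so the restricted Higgs bundles satisfy the hypotheses of Theorem~\ref{thm:B}. Their characters therefore converge on \(\pi_1(C)\), where \(C\) is the intersection of the curve with \(V\). The map \(\pi_1(C)\to\pi_1(V)\) is surjective, by the Lefschetz theorem for quasi-projective varieties \cite{GM}.
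\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
The Higgs bundle in question is \(E_i=\bigoplus_{j=1}^rK_{X_i}^{(r+1-2j)/2}\). Its Higgs field has nonzero constants on the subdiagonal, and multiples of the \(q_{j,i}\) above the diagonal. After passing to a subsequence, the chosen square roots of \(K_{X_i}\) converge on the smooth locus. On the collars, use the orthogonal flat metric induced by \(|dz/z|=1\). The functions \(q_{j,i}/(dz/z)^j\) are bounded by the maximum principle. So the bundles converge holomorphically to the parabolic Higgs bundle \(E\) of \((q_j)_j\).

On a component \(Y'\), the \(j\)-th summand has degree \(-(r+1-2j)\chi(Y')/2\), and \(\chi(Y')<0\). Filter \(E\) by the sums of its first \(j\) summands. The Higgs field maps each graded piece isomorphically to the next. Hence an invariant subbundle of rank \(m<r\) has nonzero graded pieces exactly in the last \(m\) positions, and its degree is negative. Thus \(E\) is stable, and Theorem~\ref{thm:A}(1) applies. The projective monodromy does not depend on the square root, so the whole sequence converges.
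\end{proof}

\section*{AI Disclosure}
This paper, including its proofs, was written by an AI system. It has not been checked by a human referee.

\end{document}
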